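\documentclass[reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\tr}{\mathcal{L}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\RS}{\widehat{\mathbb{C}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{Spectral rigidity of rational expanding circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

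\begin{abstract}
We show that the eigenvalues of the transfer operator determine a rational
expanding circle map of given degree up to finitely many conjugacy classes,
and generically up to conjugacy, once Blaschke products, their reciprocals
and Latt\`es maps are excluded. For all but countably many of the remaining
conjugacy classes there are infinitely many eigenvalues, and they determine
the multipliers of all periodic orbits on the circle.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The eigenvalues of a transfer operator are the rates at which correlations
decay (see, for example, \cite{Baladi}). They are thus among the invariants
of a chaotic system which are closest to observation, and one would like to
know how much they say about the system.

Let $\tau$ be an analytic map of the circle $\T=\{z\in\C:|z|=1\}$ which is
expanding, that is, $|\tau'|>1$ on $\T$. Writing $\phi_1,\ldots,\phi_K$ for
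its local inverse branches, the transfer operator is
\begin{equation}\label{eq:L}
 \tr f=\sum_{k=1}^K\phi_k'\cdot(f\circ\phi_k).
\end{equation}
It is compact on the bounded holomorphic functions on a suitable annulus
around $\T$.\footnote{We follow the convention of \cite{SBJ}. If $\tau$
reverses orientation, the Perron-Frobenius operator is $-\tr$.}
Let $\lambda_1,\lambda_2,\ldots$ be its non-zero eigenvalues, repeated
according to algebraic multiplicity, and let $M_n(\tau)$ be the multiset of
multipliers $(\tau^n)'(x)$ of the points $x\in\T$ with $\tau^n(x)=x$. The two
are related by the trace formula (see \cite{Ruelle} and
\cite[Section~2]{BN})
\begin{equation}\label{eq:trace}
 t_n(\tau):=\sum_j\lambda_j^n=\sum_{\Lambda\in M_n(\tau)}\frac1{\Lambda-1}\,.
\end{equation}

For $z\mapsto z^K$ the only non-zero eigenvalue is $1$. Slipantschuk,
Bandtlow and Just \cite{SBJ} asked whether there can be infinitely many, and
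found that for $z\mapsto z(\lambda-z)/(1-\overline\lambda z)$ the eigenvalues
are the powers of $\lambda$ and $\overline\lambda$. Their calculation extends
to all expanding finite Blaschke products \cite{BJS} and to the reciprocals
of these \cite{BN}. However large the degree, the spectrum depends on a
single complex number. By deforming these examples, Bandtlow and Naud
\cite{BN} obtained a dense set of maps with infinitely many eigenvalues,
together with lower bounds on their size.

Two questions remain. Which maps have infinitely many eigenvalues, and can
any others be solved explicitly? And is a map determined by its eigenvalues?
Rigidity theorems are available when the individual multipliers are given
\cite{ShubSullivan,DK,McMullen,JX}. The spectrum, however, supplies only the
one number \eqref{eq:trace} for each period, and the Blaschke products
suggest that it retains very little of the map.

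We address both questions for \emph{rational expanding circle maps}, that
is, for rational functions whose restriction to $\T$ is an expanding circle
map. These are dense among all analytic expanding circle maps. The
\emph{degree} $D$ of such a map is its degree as a rational function, and the
maps of degree $D$ are parametrised by an open set $\E_D\subset\R^{2D+2}$
(see Section~\ref{sec:prelim}). Two maps are \emph{conjugate} if they are
conjugate by a M\"obius transformation preserving $\T$, and
\emph{isospectral} if they have the same eigenvalues $\lambda_j$, with
multiplicities. We say that $\tau$ is \emph{of Blaschke type} if $\tau$ or
$1/\tau$ is a finite Blaschke product, and \emph{exceptional} if it is of
Blaschke type or a Latt\`es map. Our first result is that the explicitly
solved examples are misleading.

\begin{theorem}\label{thm:main}
For rational expanding circle maps of any given degree $D$ the following
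hold.
\begin{enumerate}[(a)]
\item There is a number $N(D)$ such that any set of mutually isospectral
non-exceptional maps meets at most $N(D)$ conjugacy classes.
\item Outside a proper real algebraic subset of $\R^{2D+2}$, a map which is
not of Blaschke type is conjugate to every map of degree $D$ isospectral
with it.
\item For each $\ell$, the non-exceptional maps with at most $\ell$ non-zero
eigenvalues form finitely many conjugacy classes.
\end{enumerate}
\end{theorem}

Neither kind of exceptional map can be admitted in (a) or (c), see
Remark~\ref{rem:exceptions}. Parts (a) and (b) are the counterparts, for
transfer operator spectra, of theorems of McMullen \cite{McMullen} and of Ji
and Xie \cite{JX} on the multipliers of all cycles in the Riemann sphere,
both of which enter the proof.

Our second result concerns individual maps. Call a rational map
\emph{algebraic} if it is M\"obius conjugate to one with coefficients in
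$\Qb$, and \emph{transcendental} otherwise. Only countably many conjugacy
classes are algebraic.

\begin{theorem}\label{thm:trans}
Let $\tau$ be a rational expanding circle map which is transcendental and
not exceptional.
\begin{enumerate}[(a)]
\item No finitely generated subfield of $\C$ contains all the traces
$t_n(\tau)$. In particular, $\tr$ has infinitely many non-zero eigenvalues.
\item If a rational expanding circle map $\tilde\tau$, of any degree, is
isospectral with $\tau$, then $M_n(\tilde\tau)=M_n(\tau)$ for all $n$.
\end{enumerate}
\end{theorem}

The theorem applies, for instance, to $z\mapsto z^3(1-az)/(z-a)$ for every
transcendental $a\in(-1/3,1/3)$, since the multiplier at $z=1$ is then
transcendental. The traces of the maps in \cite{SBJ} lie in
$\Q(\lambda,\overline\lambda)$, so (a) says that there is no further family
of rational maps which is solvable in this way. Part (b) bears on the
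relation between mixing rates and Lyapunov exponents studied in
\cite{SBJLyap}. The Lyapunov exponent of the absolutely continuous invariant
measure is the limit of
$n^{-1}\sum_{\Lambda\in M_n(\tau)}|\Lambda|^{-1}\log|\Lambda|$, so for these
maps it is determined by the spectrum. Unlike \cite{BN}, we obtain no lower
bound on the size of the eigenvalues. Nor can we treat the countably many
algebraic classes beyond what Theorem~\ref{thm:main} says about them, and we
leave the following open.

\begin{conj}\label{conj}
Theorem~\ref{thm:trans} also holds for non-exceptional algebraic maps.
\end{conj}

The idea behind the proofs is easily described. Think of $\tau$ as a member
of an algebraic family, and continue the multiplier $\Lambda$ of a fixed
point on $\T$ to a complex parameter at which it is a $q$-th root of unity.
There the term $1/(\Lambda^q-1)$ of $t_q$ has a pole. It can be cancelled
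only by cycles which are parabolic at the same parameter, and by a theorem of
Fatou their number is bounded independently of $q$. For a Blaschke product
every repelling cycle lies on $\T$, so these cycles are counted in
\eqref{eq:trace} and the poles cancel. For any other map, $\T$ carries a
vanishing proportion of the Galois conjugates of a long cycle. We can
therefore choose a conjugate of \eqref{eq:trace} in which none of the
cancelling cycles occurs. The pole survives, and it reveals $\Lambda$. The
use of arithmetic equidistribution in the study of multipliers goes back to
Huguin \cite{Huguin}, and valuations are used to separate multipliers in the
work of Ji, Xie and Zhang \cite{JXZ}.

Section~\ref{sec:prelim} fixes notation and lists the results from complex
dynamics on which we rely. In Section~\ref{sec:galois} we study Galois
conjugates of periodic points. The argument just sketched is carried out in
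Section~\ref{sec:poles}, which ends with the proof of
Theorem~\ref{thm:trans}. Theorem~\ref{thm:main} is deduced from it in
Section~\ref{sec:degree}.

\section{Rational circle maps}\label{sec:prelim}

In this section we describe the parameter space and single out the property
which separates maps of Blaschke type from all others.

For a polynomial $p$ of degree at most $D$ put
$p^*(z)=z^D\overline{p(1/\overline z)}$. A rational function of degree $D$
which preserves $\T$ commutes with $z\mapsto1/\overline z$, and can therefore
be written as $p/p^*$.

\begin{defn}
We denote by $\E_D\subset\C^{D+1}=\R^{2D+2}$ the set of polynomials $p$ for
which $p/p^*$ has degree $D$ and is expanding on $\T$.
\end{defn}

The set $\E_D$ is open and semialgebraic, and the number $K\geq2$ of inverse
branches is locally constant on it. The elements of $M_n(\tau)$ are real,
have modulus greater than $1$, and have sign $\omega^n$, where $\omega=\pm1$
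is the orientation of $\tau$. Since
\begin{equation}\label{eq:det}
 \prod_j(1-z\lambda_j)=\exp\Big(-\sum_{n\geq1}\frac{t_n(\tau)}{n}z^n\Big)
\end{equation}
for small $z$, two maps are isospectral exactly when all their traces agree.

From now on `period' means least period. For a subfield $F$ of $\C$ we write
$\Fb$ for its algebraic closure in $\C$. The following facts hold for every
rational map $f$ of degree $D\geq2$ of the Riemann sphere $\RS$.

\begin{itemize}
\item[(R1)] (Fatou, see \cite[\S\S8, 10, 13]{Milnor}.) The map $f$ has at
most $2D-2$ attracting cycles and finitely many non-repelling ones. If a
cycle of period $m$ has a primitive $r$-th root of unity as its multiplier
and $mr$ divides $n$, then its points are fixed points of $f^n$ of
multiplicity $\nu r+1$. Here $\nu\geq1$ does not depend on $n$, and the sum
of the $\nu$ over all such cycles is at most $2D-2$. Hence the fixed points
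of $f^n$ with multiplier $1$ have total multiplicity at most $4Dn$.

\item[(R2)] (See \cite[\S12]{Milnor}.) If no fixed point of $f$ in $\RS$ has
multiplier $1$, then their multipliers satisfy $\sum1/(\Lambda-1)=-1$.

\item[(R3)] The measure of maximal entropy $\mu_f$ has the Julia set $J(f)$
as its support, and $\mu_f(f(S))=D\mu_f(S)$ if $f$ is injective on the Borel
set $S$ \cite{Lyubich}. If $f$ is defined over a number field $E\subset\C$
and $y_1,y_2,\ldots$ are distinct periodic points, then the uniform
probability measures on the sets of $E$-conjugates of the $y_j$ converge
weakly to $\mu_f$ \cite{BR,CL,FRL}.

\item[(R4)] (McMullen \cite[Theorem~2.2]{McMullen}.) Suppose that in a family
of rational maps parametrised by an irreducible quasiprojective variety the
periods of the attracting cycles are bounded. Then either all members are
M\"obius conjugate, or all are Latt\`es maps.

\item[(R5)] (See \cite{MilnorLattes}.) The map $f$ is a Latt\`es map if and
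only if there is a function $\nu\colon\RS\to\{1,2,3,4,6\}$, equal to $1$
except at three or four points, with $\nu(f(z))=\nu(z)\deg_zf$ for all $z$.
The multipliers of a Latt\`es map are algebraic numbers.
\end{itemize}

We also recall that the group $\Aut(f)$ of M\"obius transformations commuting
with $f$ is finite \cite[\S4.7]{Silverman}.

\begin{lem}\label{lem:basic}
Let $\tau$ be a rational expanding circle map.
\begin{enumerate}[(a)]
\item If $\tau$ is of Blaschke type, then its traces lie in a finitely
generated field.
\item If $\tau$ is not of Blaschke type, then $K<D$. Whenever $K<D$ we have
$\mu_\tau(\T)=0$.
\item The map $\tau$ has finitely many invariant circles, and only one if
$\Aut(\tau)$ is trivial. The algebraic maps form countably many conjugacy
classes.
\end{enumerate}
\end{lem}

\begin{proof}
In case (a), the even iterates of $\tau$ preserve both components of
$\RS\setminus\T$. By the Schwarz lemma each component contains at most one
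periodic point, and this point is attracting. By (R2), every $t_n(\tau)$ lies
in the field generated by the multipliers of these points.

If $K=D$, then $\tau^{-1}(\T)=\T$, so $\tau$ maps the unit disk properly onto
a component of $\RS\setminus\T$ and is of Blaschke type. In general, $\T$ is
a disjoint union of $K$ arcs, each mapped bijectively onto $\T$, and (R3)
gives $\mu_\tau(\T)=(K/D)\mu_\tau(\T)$. This proves (b).

A rational map commutes with the reflection in any invariant circle, and the
composition of two such reflections lies in $\Aut(\tau)$. Finally, for a
given $f$, the conjugacy class of a circle map $h\circ f\circ h^{-1}$ is
determined by the $f$-invariant circle $h^{-1}(\T)$. This proves (c).
\end{proof}

\begin{rem}\label{rem:exceptions}
Both kinds of exceptional map come in non-trivial isospectral families. The
Blaschke products $z^2(z-a)/(1-\overline az)$ with $|a|<1$ all have $1$ as
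their only non-zero eigenvalue \cite{BJS}. For the other kind, consider
$u\mapsto5u$ on $\C/(\Z+iT\Z)$ with $T>0$. It commutes with $u\mapsto-u$ and
with $u\mapsto\overline u+iT/2$. The resulting Latt\`es map of degree $25$
therefore preserves a circle, the image of the line
$\operatorname{Im}u=T/4$. On this circle it is analytically conjugate to
$z\mapsto z^5$, and for large $T$ it is expanding in a suitable M\"obius
coordinate. Note also that $\tau_1\circ\tau_2$ and $\tau_2\circ\tau_1$ are
always isospectral, so that uniqueness cannot be expected for every
non-exceptional map.
\end{rem}

\section{Galois conjugates of periodic points}\label{sec:galois}

We need two consequences of the equidistribution theorem in (R3). The first
is that few conjugates of a long cycle lie on the circle.

\begin{lem}\label{lem:scarce}
Let $\tau$ be a rational expanding circle map, not of Blaschke type, which is
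defined over a finitely generated field $F\subset\C$. There is a sequence
$\varepsilon_n\to0$ such that, for every periodic point $y\in\RS$ of period
at least $n$, the proportion of $F$-conjugates of $y$ lying on $\T$ is at
most $\varepsilon_n$.
\end{lem}

\begin{proof}
If $F$ is a number field, this follows from (R3) and
Lemma~\ref{lem:basic}(b), because $\T$ is closed. We reduce the general case
to this one by specialisation.

Write $\tau=p/p^*$, let $F_0\subset\R$ be generated by the real and imaginary
parts of the coefficients of $p$, and put $F_1=F_0(i)$. It suffices to treat
$F=F_1$. Indeed, the statement for a field implies the statement for any
subfield over which $\tau$ is defined, so we may assume $F\supset F_1$. Then
$F'=F\cap\overline{F_1}$ is finite over $F_1$, and the conjugates of $y$ over
$F$ are its conjugates over $F'$. Passing from $F_1$ to $F$ thus multiplies
$\varepsilon_n$ by at most $[F':F_1]$.

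Write $F_0=\Q(\theta,\alpha)$, where $\theta\in\R^r$ is a transcendence basis
and $H(\theta,\alpha)=0$ for an irreducible $H\in\Q[u,w]$. On a ball
$U\subset\R^r$ around $\theta$ there is a real analytic solution $\alpha(u)$
of $H(u,\alpha(u))=0$ with $\alpha(\theta)=\alpha$ and
$\partial_wH(u,\alpha(u))\neq0$. In this way each element of the ring
$R=\Q(i)[\theta,\alpha]$ extends to an analytic function on $U$. After
multiplying by a real denominator, $p$ has coefficients in $R$. Shrinking
$U$, we obtain rational expanding circle maps $\tau_u$, $u\in U$, with
$\tau_\theta=\tau$ and with the same $D$ and $K$.

Fix $b\in U\cap\Q^r$. The functions in $R$ and all their derivatives take
values at $b$ in the number field $E=\Q(i,\alpha(b))$. Let $\varepsilon_n$ be
the sequence belonging to $\tau_b$ and $E$. Since the periodic points of
$\tau_u$ on $\T$ are repelling, each periodic point $x\in\T$ of $\tau$ has an
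analytic continuation $x(u)\in\T$ to all of $U$. Distinct points remain
distinct, and so periods are preserved.

Now let $y\neq\infty$ have period $m\geq n$. Let $P\in R[z]$ be a non-zero
scalar multiple of its minimal polynomial over $F_1$, and let
$x_1,\ldots,x_s$ be the roots of $P$ on $\T$. Up to a non-zero factor in $R$,
the numerator of $\tau^m(z)-z$ equals $PQ$ with $Q\in R[z]$. Its roots on
$\T$ are simple, so $Q(x_j)\neq0$. Consequently
\begin{equation}\label{eq:cont}
 P(u,x_j(u))=0\qquad(j=1,\ldots,s)
\end{equation}
for $u$ near $\theta$, and hence on $U$. Let $\beta$ be a multi-index of
least order for which $P_0=\partial_u^\beta P(b,\cdot)\in E[z]$ is not the
zero polynomial. Applying $\partial^\beta$ to \eqref{eq:cont} at $b$ gives
$P_0(x_j(b))=0$. The roots of $P_0$ therefore include all $E$-conjugates of
the $s$ points $x_j(b)\in\T$, which have period $m$. It follows that
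$s\leq\varepsilon_n\deg P_0\leq\varepsilon_n\deg P$.
\end{proof}

We next turn to multipliers. An automorphism $\sigma$ of the field $\C$ acts
on rational maps through their coefficients. It sends a cycle of $f$ with
multiplier $\Lambda$ to a cycle of $\sigma f$ of the same period with
multiplier $\sigma\Lambda$.

\begin{lem}\label{lem:share}
If $f$ has degree $D\geq2$ and $\Lambda$ is transcendental, then for each $m$
the fixed points of $f^m$ with multiplier $\Lambda$ form at most $2D-2$
cycles of $f$.
\end{lem}

\begin{proof}
Choose $\sigma$ with $|\sigma\Lambda|<1$ and apply (R1) to $\sigma f$.
\end{proof}

The second consequence of equidistribution is that transcendental multipliers
are the rule.

\begin{prop}\label{prop:transmult}
Let $f$ be a transcendental rational map of degree $D\geq2$ which is not a
Latt\`es map. Then only finitely many cycles of $f$ have an algebraic
multiplier.
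\end{prop}

\begin{proof}
Let $a$ be the coefficient vector of $f$. In the space of coefficient vectors
of maps of degree $D$, take the smallest subvariety over $\Qb$ containing
$a$, and let $B$ be its smooth locus. Then $B$ is irreducible, contains $a$,
and parametrises a family $f_u$ with $f_a=f$. Fix a point $b\in B$ with
algebraic coordinates and a number field $E$ over which $B$ and $b$ are
defined.

The irreducible components of the hypersurface
\[ Z_n=\{(u,z)\in B\times\RS: f_u^n(z)=z\} \]
are defined over $\Qb$, and the multiplier $(f_u^n)'(z)$ is a regular
function on each of them. Near a point where the multiplier is not $1$, the
set $Z_n$ is a graph over $B$. Thus a component on which the multiplier is a
constant other than $1$ is a finite unbranched covering of $B$. Call a point
$y$ of period $n$ for $f_b$ \emph{rigid} if $(b,y)$ lies on such a component
of $Z_n$. The set of rigid points is invariant under $\Gal(\Qb/E)$.

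Suppose that infinitely many cycles of $f$ have algebraic multipliers, and
let $x$ belong to a repelling one, of period $n$. Then $(a,x)$ is a generic
point over $\Qb$ of its component of $Z_n$, so the multiplier is constant on
this component. A repelling point is a simple fixed point of every iterate
which fixes it. Continuations of distinct repelling points therefore cannot
meet while they remain repelling, and in particular the period is $n$ along
the whole component. Hence $f_b$ has infinitely many rigid points. By (R3)
and (R1), the set $\Sigma$ of repelling rigid points is dense in $J(f_b)$.

The points of $\Sigma$ continue to holomorphic functions with disjoint graphs
on the universal cover of $B$. By the $\lambda$-lemma \cite{MSS} this
holomorphic motion extends to $J(f_b)$. By continuity the extension commutes
with the dynamics and takes values in $J(f_u)$. Let $y$ be any repelling
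point of $f_b$, of period $n$, and let $Z$ be the component of $Z_n$ through
$(b,y)$. The part of $Z$ where the multiplier is not $1$ is connected and is
locally a graph, so each of its points is reached by the motion of $y$. On
this part the multiplier thus has modulus at least $1$. A non-constant
regular function on an irreducible variety omits only finitely many values,
so $y$ is rigid.

By (R1), there is a constant $C$ such that $f_b^n$ has at least $D^n+1-C$
repelling fixed points for every $n$. The same now holds for all $f_u^n$, so
no $f_u$ has an attracting cycle of period greater than $C$. By (R4), the map
$f$ is a Latt\`es map or is M\"obius conjugate to $f_b$, contrary to
hypothesis.
\end{proof}

\section{Multipliers recovered from traces}\label{sec:poles}

In this section the complex parameters of the introduction are replaced by
valuations. Let $F\subset\C$ be finitely generated. We call a valuation $v$
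of $\Fb$ \emph{geometric} if it is trivial on an algebraically closed
subfield $\kk\subset\Fb$ which maps onto the residue field. In particular,
$v$ is then trivial on $\Qb$. A rational map over $\Fb$ has \emph{good
reduction} at $v$ if it can be written with coefficients of non-negative
valuation and with resultant of valuation zero.

\begin{lem}\label{lem:fatou}
Let $f$ have degree $D\geq2$ and good reduction at a geometric valuation $v$.
Then at most $4Dn$ fixed points $y$ of $f^n$ satisfy $v((f^n)'(y)-1)>0$.
\end{lem}

\begin{proof}
The reduction $\tilde f$ is a rational map of degree $D$ over $\kk\subset\C$,
and $f^n$ has good reduction $\tilde f^n$ (see
\cite[Chapter~2]{Silverman}). The form of degree $D^n+1$ which defines the
fixed points of $f^n$ reduces to the corresponding non-zero form for
$\tilde f^n$. So the fixed points of $f^n$ reduce to those of $\tilde f^n$,
with multiplicities, and multipliers reduce to multipliers. The points in
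question reduce to fixed points with multiplier $1$, and (R1) applies.
\end{proof}

To produce a pole we must rule out identities such as
$1/(\xi-1)+1/(\xi^{-1}-1)=-1$. The next definition serves this purpose.

\begin{defn}
A finite multiset $M$ of non-zero complex numbers is \emph{admissible} if it
contains no root of unity and if, for $\xi,\xi'\in M$ and non-zero integers
$a,b$, the relation $\xi^a=(\xi')^b$ implies $ab>0$, and implies $\xi=\xi'$
when $a=b$.
\end{defn}

The multisets $M_m(\tau)$ are admissible, and admissibility is preserved by
automorphisms of $\C$.

\begin{lem}\label{lem:pole}
Let $M^1,M^2\subset F$ be admissible, and suppose that some transcendental
number has different multiplicities in $M^1$ and $M^2$. Let
$W\subset\Fb\setminus\{0\}$ be finite. Then for every sufficiently large
prime $q$ there is a geometric valuation $v$ of $\Fb$ which vanishes on $W$
and is negative on
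\begin{equation}\label{eq:Rq}
 R_q=\sum_{\xi\in M^1}\frac1{\xi^q-1}-\sum_{\xi\in M^2}\frac1{\xi^q-1}\,.
\end{equation}
\end{lem}

\begin{proof}
Let $e(\xi)$ be the multiplicity of $\xi$ in $M^1$ minus that in $M^2$, and
let $\xi_0$ be transcendental with $e(\xi_0)\neq0$. Let $S$ be the set of
$\xi\in M^1\cup M^2$ such that $\xi^a=\xi_0^b$ for some non-zero integers
$a,b$. For a suitable root $\eta$ of $\xi_0$ we can write
\[ \xi=\zeta_\xi\,\eta^{a_\xi}\qquad(\xi\in S), \]
with roots of unity $\zeta_\xi$ and non-zero integers $a_\xi$, where
$a_{\xi_0}>0$. By admissibility, within each $M^i$ the exponents $a_\xi$ have
the same sign and distinct elements have distinct exponents. The contribution
of $S$ to $R_q$ is $\rho_q(\eta^q)$, where
\[ \rho_q(u)=\sum_{\xi\in S}\frac{e(\xi)}{\zeta_\xi^q\,u^{a_\xi}-1}\,. \]

We claim that $\rho_q$ is not constant. It is finite at $0$ and $\infty$, and
\[ \rho_q(\infty)-\rho_q(0)=\sum_{\xi\in S}e(\xi)\operatorname{sgn}a_\xi . \]
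If exponents of both signs occur, then one sign belongs to $M^1$ and the
other to $M^2$. All terms of this sum then have the same sign, and the claim
follows. Otherwise all exponents are positive. Let $a$ be the least exponent
of an element with $e(\xi)\neq0$. The coefficient of $u^{-a}$ in the
expansion of $\rho_q$ at infinity is
\[ \sum_{\xi\in S,\ a_\xi=a}e(\xi)\,\zeta_\xi^{-q}. \]
Either this sum has a single term, which is non-zero, or it has two terms
$\xi,\xi'$ with $e(\xi)>0>e(\xi')$. In the latter case it can vanish only if
$(\zeta_\xi/\zeta_{\xi'})^q=1$, which fails for large primes $q$ because
$\zeta_\xi\neq\zeta_{\xi'}$. This proves the claim. It follows that $\rho_q$
has a pole $u_q$, which is a root of unity.

Complete $\eta$ to a transcendence basis of $\Fb$, and let $\kk$ be the
algebraic closure of the field generated by the other basis elements. For a
root of unity $\zeta$, let $v_\zeta$ be an extension to
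$\Fb=\overline{\kk(\eta)}$ of the order of vanishing at $\eta=\zeta$. This
valuation is geometric, and for all but finitely many $\zeta$ it vanishes on
$W\cup M^1\cup M^2$.

Consider $\xi\in(M^1\cup M^2)\setminus S$, and let $H$ be an irreducible
polynomial over $\kk$ with $H(\eta,\xi)=0$. By the theorem of Ihara, Serre
and Tate \cite{Lang}, if an irreducible plane curve has infinitely many
points whose coordinates are roots of unity, then some non-trivial monomial
$X^aY^b$ is equal to a root of unity on it. For the curve $H=0$ we would have
$b\neq0$, as $\eta$ is transcendental, and $a\neq0$, as $\xi$ is not a root
of unity. This would put $\xi$ in $S$. Hence, for all but finitely many
$\zeta$, the residue of $\xi$ at $v_\zeta$ is not a root of unity, and
$v_\zeta(\xi^q-1)=0$ for every $q$.

We have excluded a finite set of values of $\zeta$ which does not depend on
$q$. For large $q$, one of the $q$ solutions of $\zeta^q=u_q$ lies outside
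this set, and $v=v_\zeta$ is as required.
\end{proof}

The following proposition is the central step.

\begin{prop}\label{prop:key}
Let $\tau_1,\tau_2$ be rational expanding circle maps, neither of Blaschke
type, and let $\sigma$ be an automorphism of $\C$ such that
\[ t_n(\tau_1)-\sigma t_n(\tau_2)\in\Qb\qquad\text{for all }n. \]
Then for every $m$, each transcendental number has the same multiplicity in
$M_m(\tau_1)$ as in $\sigma M_m(\tau_2)$.
\end{prop}

\begin{proof}
Suppose that the conclusion fails for $M^1=M_m(\tau_1)$ and
$M^2=\sigma M_m(\tau_2)$. Put $f_1=\tau_1$ and $f_2=\sigma\tau_2$, put
$X_1=\T$ and $X_2=\sigma(\T)$, and let $D$ bound both degrees. Choose a
finitely generated field $F$ containing $M^1$, $M^2$ and the coefficients of
$f_1$ and $f_2$. Equip $G=\Gal(\Fb/F)$ with its Haar probability measure.
We apply Lemma~\ref{lem:scarce} to $\tau_1$ over $F$ and to $\tau_2$ over
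$\sigma^{-1}F$. It yields a sequence $\varepsilon_q\to0$ such that
\begin{equation}\label{eq:haar}
 \{g\in G: g^{-1}y\in X_i\}\quad\text{has measure at most }\varepsilon_q
\end{equation}
whenever $y$ is a periodic point of $f_i$ of period at least $q$.

Let $q$ be a large prime and $n=mq$. By Lemma~\ref{lem:pole} there is a
geometric valuation $v$ with $v(R_q)<0$ at which $f_1$ and $f_2$ have good
reduction. Let $P_i$ be the set of points of $X_i$ fixed by $f_i^n$ but not
by $f_i^m$. Their periods are multiples of $q$. Let $Y_i$ be the set of all
fixed points $y\in\RS$ of $f_i^n$ which have period at least $q$ and satisfy
$v((f_i^n)'(y)-1)>0$. By Lemma~\ref{lem:fatou}, the set $Y_i$ consists of at
most $4Dn/q=4Dm$ cycles. Choose one point on each of them.

Split $t_n(\tau_1)-\sigma t_n(\tau_2)$ according to whether or not the period
divides $m$, and apply an element $g\in G$. Since $R_q\in F$, we obtain
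\[
 R_q+\sum_{x\in P_1}\frac1{(f_1^n)'(gx)-1}
    -\sum_{x\in P_2}\frac1{(f_2^n)'(gx)-1}\in\Qb .
\]
As $v(R_q)<0$, one of the other terms has negative valuation too. That is,
$gx\in Y_i$ for some $i$ and some $x\in P_i$. Since $X_i$ is invariant under
$f_i$, one of the chosen points $y\in Y_i$ satisfies $g^{-1}y\in X_i$. Thus
$G$ is covered by at most $8Dm$ of the sets \eqref{eq:haar}, and
$1\leq8Dm\,\varepsilon_q$. This is false for large $q$.
\end{proof}

Comparing a map with itself gives a slightly stronger form of
Theorem~\ref{thm:trans}(a), which will be needed in the next section.

\begin{prop}\label{prop:field}
Let $\tau$ be a transcendental, non-exceptional rational expanding circle
map. There is no finitely generated field $F\subset\C$ such that
$t_n(\tau)\in F+\Qb$ for all $n$.
\end{prop}

\begin{proof}
Suppose that $F$ is such a field. We may assume that $\tau$ is defined over
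it. Let $m$ be a large prime. The number of cycles of period $m$ on $\T$
tends to infinity with $m$, and by Proposition~\ref{prop:transmult} their
multipliers are transcendental. By Lemma~\ref{lem:share}, at most
$(D+1)(2D-2)$ of these cycles have a multiplier which is the $m$-th power of
the multiplier of a fixed point of $\tau$ in $\RS$. Let $\Lambda$ be the
multiplier of one of the others. Then the set $Y$ of fixed points of $\tau^m$
in $\RS$ with multiplier $\Lambda$ consists of at most $2D-2$ cycles, all of
period $m$. Choose one point on each.

Let $g\in\Gal(\Fb/F)$, and extend $g^{-1}$ to an automorphism $\sigma$ of
$\C$. Then $t_n(\tau)-\sigma t_n(\tau)\in\Qb$ for all $n$. By
Proposition~\ref{prop:key} there is a fixed point $x\in\T$ of $\tau^m$ with
multiplier $g^{-1}\Lambda$, and so $gx\in Y$. Hence $g^{-1}y\in\T$ for one of
the chosen points $y$. Since $g$ was arbitrary, Lemma~\ref{lem:scarce} gives
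$1\leq(2D-2)\varepsilon_m$, which is false for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
The first assertion of (a) is contained in Proposition~\ref{prop:field}. The
second follows, because finitely many eigenvalues would generate a field
containing all the traces.

For (b), note that $\tilde\tau$ is not of Blaschke type, by (a) and
Lemma~\ref{lem:basic}(a). Proposition~\ref{prop:key}, with $\sigma$ the
identity, shows that $M_m(\tau)$ and $M_m(\tilde\tau)$ have the same
transcendental elements for every $m$. In particular, $\tilde\tau$ has a
transcendental multiplier, so it is neither algebraic nor a Latt\`es map. By
Proposition~\ref{prop:transmult}, each of the two maps has only finitely many
cycles with algebraic multiplier.

Fix $m$, and let $q$ be a prime exceeding the periods of all these cycles.
For either map, the algebraic elements of $M_{mq}$ are the $q$-th powers of
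the algebraic elements of $M_m$. Writing $e(\xi)$ for the difference of the
multiplicities of $\xi$ in $M_m(\tau)$ and $M_m(\tilde\tau)$, the equation
$t_{mq}(\tau)=t_{mq}(\tilde\tau)$ thus becomes
\[ \sum_\xi\frac{e(\xi)}{\xi^q-1}=0. \]
The two maps have the same orientation, namely the sign of $t_1$. So the
numbers $\xi$ are real, of the same sign, and of modulus greater than $1$. If
some $e(\xi)$ were non-zero, then the corresponding term with least $|\xi|$
would dominate as $q\to\infty$. Hence $M_m(\tau)=M_m(\tilde\tau)$.
\end{proof}

\section{Circle maps of a fixed degree}\label{sec:degree}

So far we have dealt with one transcendental map at a time. We now fix $D$
and pass to statements about the whole of $\E_D$, beginning with the maps
which are as transcendental as possible.

Call a rational map of degree $D$ \emph{generic} if it is M\"obius conjugate
to a map whose $2D+2$ coefficients are algebraically independent over $\Q$.
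Equivalently, it represents a generic point of the moduli space of maps of
degree $D$, which is an irreducible variety over $\Q$ of dimension $2D-2$
\cite[\S4.4]{Silverman}. Any two generic maps differ by a M\"obius
conjugation and an automorphism of $\C$. We write $\widehat M_m(f)$ for the
multiset of multipliers of all $D^m+1$ fixed points of $f^m$ in $\RS$, and
quote two further results.

\begin{itemize}
\item[(R6)] (See \cite{LS,Morton}.) For $n\geq2$, the Galois group over
$\C(c)$ permutes the cycles of period $n$ of $z^D+c$ as the full symmetric
group.

\item[(R7)] (Ji and Xie \cite{JX}.) On a non-empty Zariski open subset of the
moduli space, the map $f\mapsto(\widehat M_m(f))_{m\geq1}$ is injective.
\end{itemize}

Two given generic maps can be moved into this open subset simultaneously by
an automorphism of $\C$. Thus generic maps with the same multisets
$\widehat M_m$ are M\"obius conjugate.

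\begin{lem}\label{lem:generic}
Let $f$ be generic and defined over a finitely generated field $F$.
\begin{enumerate}[(a)]
\item Each $\widehat M_m(f)$ is admissible and has transcendental elements.
Its algebraic elements, if any, are equal to $D^m$.
\item For all large $n$, the multipliers of the cycles of period $n$ are
distinct and are conjugate over $F$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), we may take $f$ close to $z^D$, with algebraically independent
coefficients. Near $z^D$ the elements of $\widehat M_m$ are holomorphic
branches of algebraic functions of the coefficients, and a relation over
$\Qb$ which they satisfy at $f$ holds identically. At $z^D$ they take the
value $D^m$, except for the two belonging to $0$ and $\infty$, which vanish.
These two are algebraically independent, as the maps
$z(z^{D-1}+s)/(1+s'z^{D-1})$ show. A relation $\xi^a=(\xi')^b$ between
distinct elements can therefore only involve branches with value $D^m$. It
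then forces $a=b$, so $\xi/\xi'$ is a constant, equal to $1$. All assertions
of (a) follow.

For (b), we may enlarge $F$ and assume that the coefficients of $f$ are
algebraically independent. Let $F_0$ be the field they generate, and let
$r_n$ be the number of cycles of period $n\geq2$. The group
$\Gal(\overline{F_0}/F_0)$ permutes these cycles as the full symmetric group,
since by (R6) the monodromy of the subfamily $z^D+c$ already does. The image
of $\Gal(\Fb/F)$ has index at most $[F\cap\overline{F_0}:F_0]$. For large $n$
this is less than $r_n$, so the image contains the alternating group and is
doubly transitive. The $r_n$ multipliers are thus conjugate, and are either
distinct or all equal. By (a), Proposition~\ref{prop:transmult} applies to
$f$, and together with Lemma~\ref{lem:share} it excludes the second
alternative for large $n$.
\end{proof}

\begin{prop}\label{prop:generic}
Let $\tau_1,\tau_2$ be isospectral rational expanding circle maps of degree
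$D$. If $\tau_1$ is generic and not of Blaschke type, then $\tau_1$ and
$\tau_2$ are conjugate.
\end{prop}

\begin{proof}
Having a transcendental multiplier, $\tau_1$ is transcendental and is not a
Latt\`es map. Theorem~\ref{thm:trans}(b) gives $M_n(\tau_1)=M_n(\tau_2)$ for
all $n$. By induction on $n$, the cycles of period $n$ on $\T$ have the same
multipliers for both maps. Let $F$ be a finitely generated field of
definition for both, and take $F$-conjugates of one such multiplier. By
Lemma~\ref{lem:generic}(b), for $n$ at least some $n_1$, the $r_n$ distinct
multipliers of period $n$ of $\tau_1$ in $\RS$ are all multipliers of period
$n$ of $\tau_2$. Since $\tau_1$ has no parabolic cycle, no map of degree $D$
has more than $r_n$ cycles of period $n$. So the two maps have the same
multipliers in every period $n\geq n_1$. We may assume that all these cycles
are repelling.

Next we show that $\tau_2$ is generic. Let $\kk$ be the algebraic closure of
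the field generated by these multipliers, and consider the smallest variety
of maps over $\kk$ which contains $\tau_1$. The symmetric functions of the
multipliers of period $n$ extend to regular functions on the moduli space,
defined over $\Q$ \cite[\S4.5]{Silverman}. For $n\geq n_1$ they are constant
on our variety, whose members therefore have no attracting cycles of period
$n\geq n_1$. By (R4), $\tau_1$ is M\"obius conjugate to a map defined over
$\kk$, so $\kk$ has transcendence degree at least $2D-2$. But $\kk$ is
algebraic over the field of moduli of $\tau_2$. Hence $\tau_2$ is generic.

To recover the short cycles, fix $m$ and let $q\geq n_1$ be prime. Apply (R2)
to $\tau_1^{mq}$ and $\tau_2^{mq}$, and subtract. The points of period at
least $q$ cancel, leaving $R_q=0$, where $R_q$ is the expression
\eqref{eq:Rq} for $M^i=\widehat M_m(\tau_i)$. By Lemmas~\ref{lem:generic}(a)
and~\ref{lem:pole}, these two multisets have the same transcendental
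elements. They have the same size, and all their other elements equal $D^m$.
Thus $\widehat M_m(\tau_1)=\widehat M_m(\tau_2)$ for all $m$, and by (R7) the
maps are M\"obius conjugate.

Finally, an element $h\in\Aut(\tau_1)$ preserves every long cycle, as their
multipliers are distinct. If the period is a prime larger than the order of
$h$, then $h$ fixes the cycle pointwise. So $\Aut(\tau_1)$ is trivial, and by
Lemma~\ref{lem:basic}(c) the conjugacy preserves $\T$.
\end{proof}

It remains to spread these results over $\E_D$, for which we use real
algebraic geometry. Recall that a Nash function is a real analytic function
with semialgebraic graph.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:trace}, each $t_n$ is a Nash function on $\E_D$ whose graph is
defined over $\Q$. The ring of Nash functions on an open semialgebraic set is
Noetherian \cite[\S8.7]{BCR}. Applying this to $\E_D\times\E_D$, we find
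$n_0$ such that two maps of degree $D$ are isospectral as soon as their
traces $t_1,\ldots,t_{n_0}$ agree. Isospectrality is thus a semialgebraic
equivalence relation defined over $\Q$. So is conjugacy. The exceptional maps
form a semialgebraic set defined over $\Q$, by (R5) and because Blaschke type
means $K=D$. By definable choice \cite[Chapter~6]{vdD} there is a
semialgebraic set $\mathcal R\subset\E_D$, defined over the real algebraic
numbers, which contains exactly one point from each non-exceptional conjugacy
class.

For (a), observe that the isospectrality classes in $\mathcal R$ form a
semialgebraic family. Hence there is $N=N(D)$ such that each class has at
most $N$ elements or is uncountable \cite[Chapter~3]{vdD}. Suppose that some
class has more than $N$ elements. The union of all such classes is
semialgebraic and defined over the real algebraic numbers, so by the
Tarski-Seidenberg principle it contains a point with algebraic coordinates.
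The class of this point is uncountable, and all its members have algebraic
traces. By Lemma~\ref{lem:basic}(c) one of them is transcendental, which
contradicts Proposition~\ref{prop:field}.

For (b), consider the points of $\E_D$ which are not of Blaschke type and
for which the conclusion fails. They form a semialgebraic set. If the real
and imaginary parts of the coefficients of $p$ are algebraically independent,
then so are the coefficients of $p$ and $p^*$ together, and $p/p^*$ is
generic. Such points are dense, and by Proposition~\ref{prop:generic} our set
contains none of them. It therefore has empty interior, and lies in a proper
algebraic subset.

For (c), note that there are at most $\ell$ non-zero eigenvalues exactly when
all Taylor coefficients of \eqref{eq:det} of order greater than $\ell$
vanish. These coefficients are Nash functions on $\E_D$, so by the Noetherian
property their common zero set is semialgebraic. Its intersection with
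$\mathcal R$ is countable, by Theorem~\ref{thm:trans}(a) and
Lemma~\ref{lem:basic}(c), and is therefore finite.
\end{proof}

\bigskip

Transcendence enters our argument through the existence of valuations whose
residue field has characteristic zero, so that Fatou's bound applies to the
reduced map. For an algebraic map the residue fields have positive
characteristic, and we know of no substitute for Lemma~\ref{lem:fatou} there.
Finding one appears to be the first step towards Conjecture~\ref{conj}.

\begin{thebibliography}{99}

\bibitem{BR}
M.~Baker and R.~Rumely.
\newblock Equidistribution of small points, rational dynamics, and potential
theory.
\newblock {\em Ann. Inst. Fourier}, 56(3):625--688, 2006.

\bibitem{Baladi}
V.~Baladi.
\newblock {\em Positive Transfer Operators and Decay of Correlations}.
\newblock World Scientific, Singapore, 2000.

\bibitem{BJS}
O.~F. Bandtlow, W.~Just, and J.~Slipantschuk.
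\newblock Spectral structure of transfer operators for expanding circle maps.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 34(1):31--43,
2017.

\bibitem{BN}
O.~F. Bandtlow and F.~Naud.
\newblock Lower bounds for the Ruelle spectrum of analytic expanding circle
maps.
\newblock {\em Ergodic Theory Dynam. Systems}, 39(2):289--310, 2019.

\bibitem{BCR}
J.~Bochnak, M.~Coste, and M.-F. Roy.
\newblock {\em Real Algebraic Geometry}.
\newblock Springer, Berlin, 1998.

\bibitem{CL}
A.~Chambert-Loir.
\newblock Mesures et \'equidistribution sur les espaces de Berkovich.
\newblock {\em J. Reine Angew. Math.}, 595:215--235, 2006.

\bibitem{DK}
K.~Drach and V.~Kaloshin.
\newblock Unmarked spectral rigidity of expanding circle maps.
\newblock arXiv:2511.17452, 2025.

\bibitem{vdD}
L.~van den Dries.
\newblock {\em Tame Topology and O-minimal Structures}.
\newblock Cambridge University Press, Cambridge, 1998.

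\bibitem{FRL}
C.~Favre and J.~Rivera-Letelier.
\newblock \'Equidistribution quantitative des points de petite hauteur sur la
droite projective.
\newblock {\em Math. Ann.}, 335(2):311--361, 2006.

\bibitem{Huguin}
V.~Huguin.
\newblock Rational maps with rational multipliers.
\newblock {\em J. \'Ec. polytech. Math.}, 10:591--599, 2023.

\bibitem{JX}
Z.~Ji and J.~Xie.
\newblock The multiplier spectrum morphism is generically injective.
\newblock arXiv:2309.15382, 2023.

\bibitem{JXZ}
Z.~Ji, J.~Xie, and G.-R. Zhang.
\newblock Space spanned by characteristic exponents.
\newblock arXiv:2308.00289, 2023.

\bibitem{Lang}
S.~Lang.
\newblock Division points on curves.
\newblock {\em Ann. Mat. Pura Appl.}, 70:229--234, 1965.

\bibitem{LS}
E.~Lau and D.~Schleicher.
\newblock Internal addresses in the Mandelbrot set and irreducibility of
polynomials.
\newblock Stony Brook IMS Preprint 1994/19.

\bibitem{Lyubich}
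M.~Lyubich.
\newblock Entropy properties of rational endomorphisms of the Riemann sphere.
\newblock {\em Ergodic Theory Dynam. Systems}, 3(3):351--385, 1983.

\bibitem{MSS}
R.~Ma\~n\'e, P.~Sad, and D.~Sullivan.
\newblock On the dynamics of rational maps.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup.}, 16(2):193--217, 1983.

\bibitem{McMullen}
C.~McMullen.
\newblock Families of rational maps and iterative root-finding algorithms.
\newblock {\em Ann. of Math.}, 125(3):467--493, 1987.

\bibitem{Milnor}
J.~Milnor.
\newblock {\em Dynamics in One Complex Variable}.
\newblock Princeton University Press, Princeton, third edition, 2006.

\bibitem{MilnorLattes}
J.~Milnor.
\newblock On Latt\`es maps.
\newblock In {\em Dynamics on the Riemann Sphere}, pages 9--43. European
Mathematical Society, Z\"urich, 2006.

\bibitem{Morton}
P.~Morton.
\newblock Galois groups of periodic points.
\newblock {\em J. Algebra}, 201(2):401--428, 1998.

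\bibitem{Ruelle}
D.~Ruelle.
\newblock Zeta-functions for expanding maps and Anosov flows.
\newblock {\em Invent. Math.}, 34(3):231--242, 1976.

\bibitem{ShubSullivan}
M.~Shub and D.~Sullivan.
\newblock Expanding endomorphisms of the circle revisited.
\newblock {\em Ergodic Theory Dynam. Systems}, 5(2):285--289, 1985.

\bibitem{Silverman}
J.~H. Silverman.
\newblock {\em The Arithmetic of Dynamical Systems}.
\newblock Springer, New York, 2007.

\bibitem{SBJ}
J.~Slipantschuk, O.~F. Bandtlow, and W.~Just.
\newblock Analytic expanding circle maps with explicit spectra.
\newblock {\em Nonlinearity}, 26(12):3231--3245, 2013.

\bibitem{SBJLyap}
J.~Slipantschuk, O.~F. Bandtlow, and W.~Just.
\newblock On the relation between Lyapunov exponents and exponential decay of
correlations.
\newblock {\em J. Phys. A: Math. Theor.}, 46(7):075101, 2013.

\end{thebibliography}
\end{document}
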